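\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\Mah}{\mathbb M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{im}

\title[Virtual homological eigenvalues near the unit circle]{Repulsion of virtual homological eigenvalues from the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a pseudo-Anosov map of a closed surface lifts to a cofinal tower of finite covers along which the limiting proportion of homological eigenvalues within distance $s$ of the unit circle is $O(s\log^2(1/s))$. One tower of covers of the mapping torus does this for all fibered structures of all its finite covers. We also show that the $L^2$-Alexander torsion of a closed hyperbolic $3$-manifold is differentiable at $t=1$.
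\end{abstract}

\maketitle

\section{Introduction}

Let $\phi:S\to S$ be a pseudo-Anosov map of a closed orientable surface, with mapping torus $M_\phi$. A finite cover of $(S,\phi)$ is a connected finite cover of $S$ together with a lift of $\phi$. The eigenvalues of such lifts on first homology are the \emph{virtual homological eigenvalues} of $\phi$.

McMullen \cite{McM} showed that their moduli usually stay away from the dilatation, and asked whether some modulus always exceeds $1$. Sun \cite{Sun} proved that this holds for $\phi$ if and only if some finite cover of $M_\phi$ has a multivariable Alexander polynomial of Mahler measure greater than $1$, and if and only if it holds for every fibered structure of every finite cover of $M_\phi$. Liu \cite{Li2} then answered the question positively, as did Hadari \cite{Ha} for surfaces with boundary.

These theorems provide one eigenvalue outside the unit circle. Abelian covers turn it into a positive but unspecified proportion, over which one has no control in deeper covers. Call a sequence of finite covers \emph{cofinal} if every finite cover is covered by all but finitely many of its terms.

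\begin{que}
Along a cofinal tower, how many homological eigenvalues can be kept at a definite distance from the unit circle?
\end{que}

The answer is almost all of them, with a nearly linear rate, and for all fibered structures at once. For a fibered class $a\in H^1(N;\Z)$, let $\Delta_N^a$ be the one-variable Alexander polynomial. Let $\nu_s(N,a)$ be the proportion of its roots $\mu$, with multiplicity, such that $e^{-s}\le|\mu|\le e^s$. We write $\Mah$ for the Mahler measure.

\begin{thm}\label{main}
There are a finite cover $(S_0,\phi_0)$ of $(S,\phi)$, with mapping torus $N$, and a cofinal tower $(N_i)$ of regular finite covers of $N$, such that the following hold for every fibered class $a$ of every finite cover of $M_\phi$, pulled back to $N_i$ for large $i$.
\begin{enumerate}
\item There is $C=C(a)$ such that, for all $0<s\le 1/2$,
$$\limsup_{i\to\infty}\nu_s(N_i,a)\le C\,s\log^2(1/s).$$
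\item $\log\Mah(\Delta^a_{N_i})/\vol(N_i)$ tends to $1/6\pi$.
\end{enumerate}
\end{thm}

Take $a$ to be the given fibration. A component $S_i$ of the fiber of $N_i$ carries a lift $\phi_i$ of $\phi$, since $N_i\to N$ is regular. The eigenvalues of $\phi_i$ and the roots of $\Delta_{N_i}^a$ have the same distribution of moduli. So for each small $\epsilon>0$ and all large $i$, at least $(\frac12-\epsilon)b_1(S_i)$ eigenvalues of $\phi_i$ have modulus greater than $1+c\,\epsilon/\log^2(1/\epsilon)$, where $c>0$ depends on neither $\epsilon$ nor $i$. The constant $\frac12$ is optimal, because eigenvalues come in pairs $\mu,\mu^{-1}$.

The rate in (1) comes from hyperbolic geometry. Let $\ell_a(s)$ be the logarithm of the full $L^2$-Alexander torsion \cite{DFL} at $t=e^s$. It is defined up to a multiple of $s$, and $\ell_a(0)=\vol/6\pi$.

\begin{thm}\label{L2}
Let $N$ be a closed orientable hyperbolic $3$-manifold and $a\in H^1(N;\R)$. Then, for some $C$ and all small $s>0$,
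$$\ell_a(s)+\ell_a(-s)-2\ell_a(0)\le C s^2\log^2(1/s).$$
\end{thm}

Liu \cite{Li1} proved that $\ell_a$ is continuous. Our proof shows that it is differentiable at $0$. By Theorem \ref{L2}, statement (2) implies statement (1) along \emph{any} cofinal regular tower. The upper bound in (2) is due to L\^e \cite{Le}; see also \cite{Li3}. Lower bounds of this kind are not automatic, as the examples of Kammeyer \cite{Ka} and Guo \cite{Gu} in related settings show. For certain non-unitary coefficients there is a spectral gap, and then there are no roots on the unit circle \cite{BV,BDHP}. Here there is no gap, and we use random characters instead.

We do not know whether Theorem \ref{main} holds along every cofinal tower, or whether the logarithms can be removed. Our covers are regular over $N$ but need not be regular over $M_\phi$, and we treat only closed surfaces.

Statement (1) is an analogue of Wegner's estimate \cite{We}. The use of mixing in Section \ref{sec:L2} follows the work of Le Masson and Sahlsten on quantum ergodicity \cite{LS}. The surface in Section \ref{sec:surface} is of the kind given by Mosher's transverse surface theorem \cite{Mo}. Section \ref{sec:transfer} intersects subsurfaces as in \cite{BCSZ}. The comparison of past and future in Section \ref{sec:proof} is modelled on Kotani theory \cite{Ko}.

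\section{Preliminaries}

All $3$-manifolds $N$ are closed, orientable and hyperbolic, and $\Gamma=\pi_1(N)$. Constants $C,c>0$ may change from line to line.

\subsection{Alexander Polynomials and Torsion}

Let $\T(N)$ be the torus of unitary characters of $H_1(N;\Z)/\mathrm{Tor}$. Tori carry Haar probability measure. We write $\tau(N,\sigma)$ for Reidemeister torsion, which is multiplicative in $\sigma$ and compatible with induction. It is normalized so that, up to signs and monomials,
$$\tau(N,\chi)=\Delta_N(\chi),\qquad \tau(N,z^a)=\Delta_N^a(z)/(z^d-1)^2;$$
see \cite{Tu}. In the first formula $b_1(N)\ge2$, $\chi\ne1$, and $\Delta_N$ is the multivariable Alexander polynomial. In the second, $d$ is the divisibility of $a$.

\begin{lem}\label{jensen}
Let $a$ be a fibered class of $N$, and $(N_i)$ a cofinal tower of regular covers of degrees $n_i$. Suppose $\liminf n_i^{-1}\log\Mah(\Delta^a_{N_i})\ge\ell_a(0)$. Then the limit exists and equals $\ell_a(0)$, and
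$$\limsup_i\nu_s(N_i,a)\le\frac{\ell_a(2s)+\ell_a(-2s)-2\ell_a(0)}{s\,\|a\|},$$
where $\|a\|$ is the Thurston norm.
\end{lem}

\begin{proof}
Use a cell structure with one $0$-cell and one $3$-cell. Then torsion has the form $\det P/(\det(1-g)\det(1-g'))$, where $P$ is a square matrix over $\Z\Gamma$ and $a(g),a(g')\ne0$. The same formula with Fuglede--Kadison determinants gives $e^{\ell_a}$; see \cite{Tu,DFL}.

Let $\sigma_i$ be the permutation representation of $N_i$, and let $f_i(s)$ be the mean of $n_i^{-1}\log|\tau(N,\sigma_i\otimes z^a)|$ over $|z|=e^s$. The denominators contribute equally to $f_i(s)$ and to $\ell_a(s)$. For the numerator, $\log|\det P|\le\frac12\tr\log(P^*P+\delta)$, and the normalized right side converges to its $L^2$-counterpart. Letting $\delta\to0$ gives $\limsup f_i(s)\le\ell_a(s)$.

The divisibility of $a$ in $N_i$ is $o(n_i)$, so $\deg\Delta^a_{N_i}=n_i\|a\|+o(n_i)$. By Jensen's formula, $n_if_i(0)=\log\Mah(\Delta^a_{N_i})$ and
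$$n_i\big(f_i(2s)+f_i(-2s)-2f_i(0)\big)=\sum_\mu\max\{0,\,2s-|\log|\mu||\}+o(n_i).$$
Both assertions follow.
\end{proof}

\begin{lem}\label{abelian}
Let $b_1(N)\ge2$, let $a$ be fibered, and let $\T\subset\T(N)$ be a subtorus containing the circle $\{z^a\}$. Let $N[q]$ be the abelian cover whose character group is the $q$-torsion $\T[q]$. Then
$$\lim_{q\to\infty}|\T[q]|^{-1}\log\Mah(\Delta^a_{N[q]})=\int_\T\log|\Delta_N|.$$
\end{lem}

\begin{proof}
As in \cite{Sun}, $\log\Mah(\Delta^a_{N[q]})$ is the sum over $\chi\in\T[q]$ of $\log\Mah(\Delta_N(\chi z^a))$. This function of $\chi$ is continuous, because the extreme coefficients in $z$ have modulus one. Its integral over $\T$ is the right side.
\end{proof}

\subsection{Periodic Functions}

By \cite{Ag,MM}, finitely generated subgroups $H_1,H_2<\Gamma$ and their double cosets are separable. By \cite[Corollary 1.2]{Mi}, it follows that each finite index normal subgroup $\Gamma_1$ contains another one, $\Gamma'$, with
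\begin{equation}\label{WZ}
H_1\Gamma'\cap H_2\Gamma'\subset(H_1\cap H_2)\Gamma_1 .
\end{equation}
A function on a $\Gamma$-set is \emph{periodic} if it is invariant under a finite index subgroup.

\begin{lem}\label{periodic}
Let $X_1,\dots,X_r$ be $\Gamma$-sets in which all finite intersections of stabilizers that occur in tuples of $Z$ are finitely generated, where $Z\subset\prod X_j$ consists of finitely many orbits. Then every periodic function on $Z$ factors through $\prod\Gamma'\backslash X_j$ for some finite index normal subgroup $\Gamma'$.
\end{lem}

\begin{proof}
By induction we may take $r=2$. Let the function be invariant under a normal subgroup $\Gamma_1$ of finite index. For an orbit representative $(x_1,x_2)$ with stabilizers $H_1,H_2$, the set $\{g:(x_1,gx_2)\in Z\}$ is a finite union of double cosets. Choose $\Gamma'\subset\Gamma_1$ that misses those other than $H_1H_2$ and satisfies \eqref{WZ}, for all representatives. If $g\in\Gamma'$ and $(x_1,gx_2)\in Z$, then $g=h_1h_2$ with $h_j\in H_j$, and $h_1\in(H_1\cap H_2)\Gamma_1$. So $(x_1,gx_2)=h_1(x_1,x_2)$ lies in $\Gamma_1(x_1,x_2)$.
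\end{proof}

\subsection{Finite von Neumann Algebras}

Let $\cM$ be a von Neumann algebra with a faithful normal finite trace, and let $\cU$ be its algebra of affiliated operators \cite[Chapter 8]{Lu}. We identify a projection in a matrix algebra over $\cM$ with its range, which is a right $\cU$-module. We call it a \emph{subspace}, and its trace is its dimension. An invertible operator preserves dimensions. So if it maps a subspace into itself, it maps it onto itself. The Fuglede--Kadison determinant is multiplicative on the algebra of operators $x$ with $\tr\log^+|x|<\infty$ \cite{HS}.

We will use tracial ultraproducts of algebras of random matrices, with the expected normalized trace. A sequence of random matrices is \emph{bounded in measure} if the expected proportion of singular values above $x$ tends to $0$ as $x\to\infty$, uniformly along the sequence. Such sequences define elements of $\cU$, compatibly with the algebraic operations. Their singular value distributions converge weakly along the ultrafilter.

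\section{The $L^2$-Alexander torsion near $1$}\label{sec:L2}

Represent $a$ by a smooth closed form, lifted to $\HH^3$. Traces and Hilbert--Schmidt norms $\|\cdot\|_2$ are taken over $\Gamma$. Let $\Lambda=|{*d}|$ act on coexact $L^2$ one-forms, and let $E_x$ be its spectral projection for $[0,x]$. The spectral density of $\Lambda$ at $k$ is proportional to $1+k^2$ \cite{CH}. So the kernel of $E_x$ is $O(x)$ on the diagonal for $x\le1$.

\begin{lem}\label{mixing}
Let $L\omega=*(a\wedge\omega)$. For $x,y\le1$ we have $\|E_yLE_x\|_2^2\le Cxy$.
\end{lem}

\begin{proof}
Let $G=\mathrm{PSL}_2(\mathbb C)$. The entries of the kernel $k_x$ of $E_x$ are matrix coefficients of a tempered representation of $G$, for vectors of squared norm $O(x)$ in the three-dimensional $\mathrm{SO}(3)$-type. By \cite{CHH}, $|k_x|\le Cx\,r/\sinh r$ at distance $r$. Now
$$\|E_yLE_x\|_2^2=\int_N\int_{\HH^3}\tr\big(L_p^*\,k_y(p,p')\,L_{p'}\,k_x(p',p)\big)\,dp'\,dp .$$
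Let $a_1,a_2,a_3$ be the components of $a$, as functions on the frame bundle $\Gamma\backslash G$, and let $g_r$ be the frame flow. The kernels are $G$-invariant. So in polar coordinates the integral is
$$\sum_{j,l}\int_0^\infty c_{jl}(r)\,\langle a_j,a_l\circ g_r\rangle\,dr,\qquad |c_{jl}(r)|\le Cxy\,r^2 .$$
The $a_j$ are $\mathrm{SO}(3)$-finite and have mean zero. Their correlations decay exponentially, by the spectral gap of $\Gamma\backslash G$ and \cite{CHH}.
\end{proof}

Triangulate $N$, and let $(C^*,d)$ be the $\ell^2$-cochain complex of $\HH^3$. Write $a=d\vartheta$, and let $\vartheta$ act on cochains through its values at barycenters. Then $\ell_a(s)$ is the logarithmic torsion of $d_s=e^{-s\vartheta}de^{s\vartheta}$. Let
$$D_s:(\im d^0)^\perp\to\ker d^2$$
be the compression of $d_s^1$. Write $D_s=D+sK+O(s^2)$ in operator norm.

Since $\Gamma$ is nonamenable, $d^0$ and $(d^2)^*$ are bounded below. For small $s$, therefore, $\im d_s^0$ is a closed complement of $(\im d^0)^\perp$, and $\ker d_s^2$ projects isomorphically onto $\ker d^2$. So the complex splits into $D_s$ and two isomorphisms, through invertible operators depending smoothly on $s$. Hence
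\begin{equation}\label{smooth}
\ell_a(s)-\log\det D_s\ \text{ is smooth near }0 .
\end{equation}

The operator $D$ is injective with dense image. Let $p_x$ and $q_x$ be the spectral projections of $|D|$ and $|D^*|$ for $[0,x]$. Cellular and analytic spectral density functions are dilatationally equivalent \cite[Section 2.4]{Lu}, so
\begin{equation}\label{NS}
\tr p_x=\tr q_x\le Cx .
\end{equation}

\begin{lem}\label{cellular}
For all $x,y>0$ we have $\|q_yKp_x\|_2^2\le Cxy$.
\end{lem}

\begin{proof}
By \eqref{NS} we may assume $x,y\le1$. Call an operator $q_yRp_x$ \emph{negligible} if its norm is $O(x+y)$. Its squared Hilbert--Schmidt norm is then at most $C(x+y)^2\min(x,y)\le Cxy$.

Choose an equivariant cochain map $W$ from cochains to forms, using smooth Whitney forms. Choose an equivariant cochain map $I$ from forms to cochains, integrating against compactly supported smooth forms dual to the simplices. Both are $L^2$-bounded. The map $IW$ is chain homotopic to the identity over $\R\Gamma$, since the finitely supported cochains form a free resolution of $H^3_c(\HH^3)$.

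The map $I_s=e^{-s\vartheta}Ie^{s\vartheta}$ satisfies $d_sI_s=I_s(d+s\,a\wedge)$. Differentiate this identity and $d_s^2=0$ at $s=0$, and compose with $W$. We get
$$\dot d=I(a\wedge)W+dH_1+H_2d$$
with $H_1,H_2$ bounded. So $q_yKp_x$ equals $q_yI(a\wedge)Wp_x$ up to a negligible operator.

We have $\|dWp_x\|\le Cx$ and $\|d^*I^*q_y\|\le Cy$. There are no $L^2$-harmonic forms on $\HH^3$, and the Laplacian has a spectral gap in degrees $0$ and $3$. Thus the exact part of $Wp_x$ is $dF$ with $F$ bounded. Its contribution is negligible, because $a\wedge dF=-d(aF)$. The coexact part of $I^*q_y$ is negligible for the dual reason. So are the parts of $Wp_x$ and $*I^*q_y$ on which $\Lambda>1$.

Put $f_x(k)=1_{k\le1}/(1+k/x)$. What remains is $B'f_y(\Lambda)Lf_x(\Lambda)B$ with $B,B'$ uniformly bounded. As $f_x$ and $f_y$ are decreasing, Lemma \ref{mixing} and integration by parts give
$$\|f_y(\Lambda)Lf_x(\Lambda)\|_2^2\le C\int f_x^2\int f_y^2\le Cxy.\qedhere$$
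\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
Put $\delta=s^2$, $X=(D^*D+\delta^2)^{-1/4}$ and $Y=(DD^*+\delta^2)^{-1/4}$. By \eqref{NS},
$$\|X\|_2^2=\|Y\|_2^2\le C\log(1/s),\qquad -\log\det X-\log\det Y\le\log\det D+C\delta .$$
Summing Lemma \ref{cellular} over dyadic $x,y\ge\delta$ gives $\|YKX\|_2^2\le C\log^2(1/s)$.

Write $Z_\pm=YD_{\pm s}X=YDX\pm sYKX+YR_\pm X$, where $\|R_\pm\|\le Cs^2$ and $\|YDX\|\le1$. The trace norm of $YR_\pm X$ and its squared Hilbert--Schmidt norm are both $O(s^2\log(1/s))$. In $\|Z_+\|_2^2+\|Z_-\|_2^2$ the cross terms between $YDX$ and $sYKX$ cancel. Since $\log\det Z\le\frac12\tr(Z^*Z-1)$, we obtain
$$\log\det Z_++\log\det Z_-\le Cs^2\log^2(1/s).$$
With \eqref{smooth} this proves the inequality.
\end{proof}

By \cite{Li1}, the numerator in the proof of Lemma \ref{jensen} has logarithm convex in $s$. So $\ell_a$ has one-sided derivatives at $0$, and Theorem \ref{L2} gives $\ell_a'(0+)\le\ell_a'(0-)$. On the other hand, $\log\det D_s$ is subharmonic in complex $s$ and differs from $\ell_a(\operatorname{Re}s)$ by a smooth function. This excludes a concave corner, so $\ell_a$ is differentiable at $0$. We will not use this remark.

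\section{A surface that misses one orbit}\label{sec:surface}

Let $\lambda$ be the dilatation of $\phi$ and $\alpha$ the fibration class. The universal cover of $M_\phi$ is $\cO\times\R\cong\HH^3$, where $\cO$ is the universal cover of $S$ with its singular flat metric. The suspension flow translates the last coordinate $\theta$. We write $X$ for the derivative along the flow. Vertical leaves of $\cO$ are stable, and horizontal leaves are unstable. Near a nonsingular closed orbit, in flat coordinates centered on it, the function
$$Q=\lambda^{2\theta}x^2-\lambda^{-2\theta}y^2$$
is well defined, and $XQ>0$ off the orbit.

\begin{prop}\label{lyapunov}
There are a finite cover $N\to M_\phi$ with $\alpha(\pi_1N)=\Z$, a nonsingular closed orbit $\gamma\subset N$ with orientable leaves, and a continuous map $u:N\to\R/\Z$ such that $u=\frac12+Q$ near $\gamma$ and $Xu>0$ off $\gamma$.
\end{prop}

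\begin{proof}
\emph{Step 1: a free product.} Let $\gamma\in\pi_1(M_\phi)$ represent a nonsingular closed orbit. By \cite{KM}, there is a closed orientable quasi-Fuchsian surface subgroup $F$ whose limit circle separates the fixed points of $\gamma$. Replace $\gamma$ by a high even power. By Klein combination, $\langle F,\gamma\rangle=F*\langle\gamma\rangle$ has nonempty domain of discontinuity, and the $\gamma$-translates of the circle are disjoint. Put $p=\alpha(\gamma)>0$.

Conjugate an element with $\alpha=1$ so that its fixed points lie in this domain. A suitable high power $g$ gives a free product $H=F*\langle\gamma\rangle*\langle g\rangle$ with $\alpha(g)$ prime to $p$.

Take a continuous $F$-invariant function $\HH^3\to[0,1]$ that equals $0$ and $1$ on the two sides of a neighborhood of the convex hull of $F$, with $1$ on the attracting side of $\gamma$. Average it along the flow over time $2p$. The result $v$ has $|Xv|\le1/2p$, and is locally constant outside a larger closed neighborhood $\cH$ of the hull.

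\emph{Step 2: the cyclic cover.} Fix a base point $x_0$. The function
$$u_\infty(x)=\theta(x)-p\sum_{j\in\Z}\big(v(\gamma^{-j}x)-v(\gamma^{-j}x_0)\big)$$
descends to $M_\gamma=\HH^3/\langle\gamma\rangle$. The set $\bigcup_{j\ne0}\cH\cap\gamma^j\cH$ is compact, so $Xu_\infty\ge\frac12$ outside a compact subset of $M_\gamma$. We claim that there is a compactly supported $\kappa$ with $u_\infty+\kappa=Q$ near $\gamma$ and $X(u_\infty+\kappa)>0$ off $\gamma$.

First use a cutoff to make the function equal to $Q$ near $\gamma$. Its derivative is at least $\frac12$ outside a compact set $Z_0$. The points off $\gamma$ where the derivative is nonpositive form a compact set. Let $d_h,d_v$ be the horizontal and vertical transverse distances in $\cO$ from the fixed point of $\gamma$. Then $\lambda^\theta d_h$ and $\lambda^{-\theta}d_v$ descend to $M_\gamma$, and vanish together only on $\gamma$. So each bad point lies in a thin embedded flow tube which, in one time direction, leaves $Z_0$ for good.

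For any $\eta>0$, this tube carries a compactly supported function whose derivative is as large as we like near the point, nonnegative on $Z_0$, and at least $-\eta$ elsewhere. Choose finitely many tubes first, and then $\eta$. Adding these functions proves the claim.

\emph{Step 3: a finite cover.} Let $Z\subset\HH^3$ be a compact set that contains all $\cH\cap\gamma^j\cH$ with $j\ne0$, and whose interior projects onto a set containing $\gamma\cup\operatorname{supp}\kappa$. We find finite index subgroups $F_1<F$ and $\Gamma<\pi_1(M_\phi)$, with $\Gamma\supset\langle F_1,\gamma\rangle$ and $\alpha(\Gamma)=\Z$, such that for $h\in\Gamma$:
\begin{enumerate}
\item[(a)] if $h\cH$ meets $\cH$, then $h\in F_1\langle\gamma\rangle F_1$;
\item[(b)] if $h\cH$ meets $Z$, then $h\in\langle\gamma\rangle F_1$;
\item[(c)] if $hZ$ meets $Z$, then $h\in\langle\gamma\rangle$.
\end{enumerate}
In $\pi_1(M_\phi)$, the three hypotheses define finitely many double cosets $FhF$, cosets $hF$, and elements. By normal forms in $H$, conditions (a)--(c) hold for $h\in F_1*\langle\gamma\rangle*\langle g^n\rangle$ when $F_1$ is deep enough and $n$ is large. Take $n$ prime to $p$. The excluded elements form finitely many double cosets of $F_1$, cosets of $F_1$, and elements. Separating their representatives from this subgroup gives $\Gamma$.

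Define
$$\tilde u(x)=\theta(x)-p\sum_{h\in\Gamma/F_1}\big(v(h^{-1}x)-v(h^{-1}x_0)\big)+\sum_{h\in\Gamma/\langle\gamma\rangle}\kappa(h^{-1}x).$$
Under an element of $\Gamma$, the first sum changes by the intersection number with the immersed surface $F_1$. So $\tilde u$ descends to $u:\HH^3/\Gamma\to\R/\Z$. On $Z$, by (b) and (c), $\tilde u$ differs from $u_\infty+\kappa$ by a locally constant function. A point outside $\Gamma Z$ lies in at most one $h\cH$ by (a), so $X\tilde u\ge\frac12$ there. Finally add a constant to get $u(\gamma)=\frac12$.
\end{proof}

From now on $N$ is this manifold. Let $\Sigma=u^{-1}(0)$, a closed surface transverse to the flow, with dual class $\beta$. Cut $N$ along $\Sigma$ to get $Y$, with bottom $\Sigma_-$ and top $\Sigma_+$. The flow is gradient-like for $u$, with the single critical circle $\gamma$. So $Y$ is obtained from a collar of either $\Sigma_-$ or $\Sigma_+$ by attaching one round $1$-handle.

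The local stable and unstable leaves of $\gamma$ end on $\Sigma$ in multicurves $A$ and $B$, each consisting of two curves homotopic to $\gamma$. The first return map is a homeomorphism
$$f:\Sigma\setminus A\to\Sigma\setminus B.$$
A \emph{sheet} is a component of the preimage of $\Sigma$ in $\HH^3$. A \emph{page} is a component of the preimage of $\Sigma\setminus A$.

\begin{lem}\label{sheets}
The surface $\Sigma$ is $\pi_1$-injective, and $\alpha$ is nonzero on each of its components. A page is determined by the sheet containing it and the sheet to which it flows.
\end{lem}

\begin{proof}
If $\tilde u$ is bounded above on an orbit, the orbit converges to a lift of $\gamma$. It then lies over the vertical leaf through the corresponding point of $\cO$. Conversely, $\tilde u$ has the same supremum on all orbits over that leaf. The same holds backward in time with horizontal leaves.

So $\tilde u^{-1}(j)$, for $j\in\Z$, projects homeomorphically onto the complement in $\cO$ of a nonempty union of nonsingular leaves. Each such leaf cuts the CAT(0) plane $\cO$ into two convex halves. Hence sheets project to convex open proper subsets of $\cO$, and are planes. The intersection of two such sets is connected, which gives the last assertion. If $\alpha$ vanished on a component, then $\theta$ would be bounded on a sheet, whose projection would be open and closed in $\cO$.
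\end{proof}

\section{The transfer operator}\label{sec:transfer}

The relative chain complexes of $(Y,\Sigma_\pm)$ over $\Z\Gamma$ are given by the single entry $1-\gamma$. Let $\sigma$ be a unitary representation of $\Gamma$ with $1-\sigma(\gamma)$ invertible. Both inclusions $\iota_\pm:\Sigma\to Y$ are then chain equivalences, and we define
$$V=H_1(\Sigma;\sigma),\qquad T=\iota_{+*}^{-1}\iota_{-*}:V\to V.$$
On chains, $T^{\pm1}$ are given by fixed matrices of noncommutative polynomials in group elements and $(1-\gamma)^{-1}$. Since $A$ and $B$ are acyclic, $T$ is also the map
$$V=H_1(\Sigma\setminus A;\sigma)\xrightarrow{f_*}H_1(\Sigma\setminus B;\sigma)=V.$$
So $T$ preserves the Hermitian intersection form $h$. The chain complex of $N$ is the cone of $\iota_--\iota_+$. If $H_0(\Sigma;\sigma)=0$, this gives
\begin{equation}\label{torsion}
|\tau(N,\sigma)|=|\det(1-\sigma(\gamma))|\cdot|\det(1-T)|.
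\end{equation}

Identify $V$ with the harmonic chains of a fixed triangulation. Poincar\'e duality is a chain equivalence over $\Z\Gamma$, so the operator representing $h$ and its inverse are bounded independently of $\sigma$. We give $V$ the inner product defined by the absolute value of this operator. Then $h$ is represented by a self-adjoint unitary $J$.

All this makes sense when $\sigma$ takes values in a finite von Neumann algebra $\cM$ and $\tr\sigma(g)=0$ for $g\ne1$. We then use coefficients in $\cU$, over which every essential curve is acyclic.

\begin{lem}\label{volume}
For the regular representation and every $m\ge1$,
$$\tr\log^+|T^m|\ge m\,\frac{\vol(N)}{6\pi}-|\chi(\Sigma)|\log2 .$$
\end{lem}

\begin{proof}
The operator $(1-\gamma)^{-1}$ is log-integrable with determinant $1$. So \eqref{torsion} holds for $L^2$-torsion and reads $\vol(N)/6\pi=\log\det(1-T)$. For $|\zeta|=1$, twisting by $\zeta^\beta$ preserves the trace and replaces $T$ by $\zeta T$. Multiplying over the $m$-th roots of unity gives $\log\det(1-T^m)=m\vol(N)/6\pi$. Now use $|1-T^m|^2\le2+2|T^m|^2$.
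\end{proof}

For the rest of this section, suppose that $\cM$ also contains a copy of the periodic functions on $\Gamma$, on which conjugation by $\sigma$ acts by translation. Then the local system $\cU$ is pushed forward from every finite cover of $N$. By subgroup separability, it is also pushed forward from every finite cover $\Sigma'$ of $\Sigma$. So $V$ may be computed on $\Sigma'$.

Periodic functions on the set of sheets act on $V$. For a multicurve on $\Sigma$, the space $V$ is the direct sum of the homologies of the complementary pieces, in any finite cover. So periodic functions on the set of lifted pieces act on $V$ too. A subspace \emph{splits along} the multicurve if it is invariant under them. Fix a hyperbolic metric on $\Sigma$.

\begin{lem}\label{crossing}
Let $W\subset V$ be an $h$-isotropic subspace that splits along geodesic multicurves $A_1$ and $A_2$. Then $W$ lies in the image of $H_1(\Sigma\setminus(A_1\cup A_2);\cU)$.
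\end{lem}

\begin{proof}
In a finite cover $\Sigma'$, let $\mathcal X$ be the dual graph of $A_1$. Each oriented curve $b$ of $A_2$ that crosses $A_1$ defines a closed path $[b]$ in $\mathcal X$. We first choose $\Sigma'$ so that:
\begin{enumerate}
\item[(i)] each $[b]$ is a simple cycle;
\item[(ii)] no two boundary curves of an $A_2$-piece, with the boundary orientation, have opposite cycles.
\end{enumerate}
For large $r$, a lifted oriented line of $A_2$ is determined by $r$ consecutive $A_1$-pieces along it, since two lines sharing them would be too close. Consider tuples consisting of such $r$ pieces and an $A_2$-piece adjacent to the line. The side on which the last piece lies is an invariant function of the tuple. Surface groups have Howson's property, so Lemma \ref{periodic} applies. The side is therefore determined in every deep enough cover, which gives (ii). By the same lemma, consecutive lines of $A_1$ along a line of $A_2$ stay distinct in deep covers, so the paths $[b]$ are immersed. By M.~Hall's theorem, all their elevations to some finite regular cover of $\mathcal X$ are embedded. This gives (i).

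Fix an $A_1$-piece $P$ and an $A_2$-piece $P'$ of $\Sigma'$, and let $x\in W\cap H_1(P)$. Each boundary curve $b$ of $P'$ that crosses $P$ does so in one arc. Let $\xi_b$ be the intersection number of $x$ with that arc, and let $z_b$ be the holonomy of $b$ based there. We show that all $\xi_b$ vanish. Multiplying $x$ on the right by an invertible element, we may assume they are bounded.

Let $\chi$ be a finite order character of $\pi_1(\mathcal X)$. Twisting the gluings along $A_1$ by $\chi$ gives a new local system. Its homology is again the sum of the homologies of the $A_1$-pieces, so we identify it with $V$. Let $\Psi_\chi$ be its idempotent onto $H_1(P')$. On the cyclic cover defined by $\chi$, the twisting is the coboundary of a function $\Phi$ on the $A_1$-pieces. Hence $\Psi_\chi=\Phi\Psi_1\Phi^{-1}$ preserves $W$, and $h(\Psi_\chi x,x)=0$.

To compute $\Psi_\chi x$, take the part in $P'$ of a cycle representing $x$, and close it up along each $b$ with coefficient $(1-\chi(b)z_b)^{-1}\xi_b$. The first part does not depend on $\chi$. Intersecting with $x$, we find that
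$$\sum_b\xi_b^*(1-\chi(b)z_b)^{-1}\xi_b\quad\text{is independent of }\chi .$$

Take $c\in H^1(\mathcal X;\Z)$ nonzero on all $[b]$, and let $G(\zeta)$ be this sum for $\chi=\zeta^c$. The $z_b$ have no eigenvalues. So there are projections $e$, of trace arbitrarily close to $\tr 1$, such that each $\xi_be$ has $z_b$-spectrum away from $1$. Then $G(\zeta)e$ is holomorphic on the union of $\{|\zeta|\ne1\}$ and a neighborhood of $1$, which is connected. It is constant on the roots of unity near $1$, hence constant. Thus $G(0)=G(\infty)$, that is,
$$\sum_b\operatorname{sign}(c(b))\,\xi_b^*\xi_b=0 .$$
Simple cycles are proportional only if they are equal up to sign. Move $c$ across the single hyperplane $[b_0]^\perp$ and use (ii). This gives $\sum_{[b]=[b_0]}\xi_b^*\xi_b=0$, so $\xi_{b_0}=0$.

So $x$ has zero intersection with every arc of $A_2\cap P$, and comes from the complement of these arcs. The closed curves of $A_2$ in $P$ are acyclic. Since $W$ splits along $A_1$, the lemma follows.
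\end{proof}

\begin{prop}\label{noisotropic}
Let $W\subset V$ be an $h$-isotropic subspace, invariant under $T$ and under the periodic functions on sheets. Then $W=0$.
\end{prop}

\begin{proof}
Let $\varphi,\varphi'$ be periodic functions on sheets. Then $\varphi\,T^{-1}\varphi'T$ acts on the page that flows from $E$ to $E'$ as $\varphi(E)\varphi'(E')$. By Lemmas \ref{sheets} and \ref{periodic}, $W$ splits along $A$. Applying $T$, it also splits along $B$.

By a subsurface we mean a union of complementary pieces of a geodesic multicurve. Say that a subsurface $F$ \emph{carries} $W$ if $W\subset H_1(F)$ and $W$ splits along $\partial F$. Thus $\Sigma\setminus A$ and $\Sigma\setminus B$ carry $W$, after straightening.

Suppose that $F_1$ and $F_2$ carry $W$. By Lemma \ref{crossing}, $W$ comes from $H_1(F_1\cap F_2)$. A lifted component of $F_1\cap F_2$ is the intersection of two convex lifted pieces. By Lemma \ref{periodic}, $W$ is invariant under periodic functions on these components. Discs and annuli have no first homology. Discarding them and straightening, we get a subsurface of both $F_1$ and $F_2$ that carries $W$.

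Descending chains of subsurfaces are finite, so there is a smallest subsurface $F$ carrying $W$. Up to isotopy it misses $A$ and $B$. Both $f(F)$ and $f^{-1}(F)$ carry $W$, so $f(F)$ is isotopic to $F$.

If $F$ had a boundary curve, a power of $f$ would preserve its oriented isotopy class. A nontrivial element of $\ker\beta$ would then commute with an element outside $\ker\beta$, giving $\Z^2<\Gamma$. If $F$ were closed and nonempty, its flow saturation would be open and closed in $N$, and would miss $\gamma$. So $F$ is empty and $W=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Choose a cofinal sequence of regular covers $N^i\to N$, of degrees $n=n_i$, such that the dual graph of the preimage $\Sigma^i$ of $\Sigma$ has girth tending to infinity. To do so, start from any cofinal regular sequence and pull back characteristic covers of the dual graphs.

Let $\chi\in\T(N^i)$ be Haar random, and let $T_\chi$ act on $V_\chi=H_1(\Sigma^i;\chi)$. By Lemma \ref{sheets}, $\chi$ is almost surely nontrivial on each component. Then $\dim V_\chi=n|\chi(\Sigma)|=2d$, and $h$ has signature $(d,d)$ by Riemann--Roch.

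Let $z_1,z_2,\dots$ be independent random operators on $V_\chi$, each multiplying the components of $\Sigma^i$ by independent uniform phases. Put
$$\Pi_k=z_kT_\chi\cdots z_1T_\chi .$$
Let $N^{i,k}$ be the $\Z/k$-cover of $N^i$ dual to $\beta$. Modify the pullback of $\chi$ by the phases $z_j$ along the $j$-th copy of $\Sigma^i$, and let $\sigma_{i,k}$ be the induced representation of $\Gamma$. Its space $V$ is the sum of $k$ copies of $V_\chi$, which we call \emph{levels}. Its transfer operator maps level $j-1$ to level $j$ by $z_jT_\chi$.

Since $\alpha(\gamma)\ne0$, the expected eigenvalue distribution of $\gamma$ is uniform on the circle. So $(1-\gamma)^{-1}$ is an operator of norm at most $x$ plus one of expected relative rank $O(1/x)$. By the polynomial formula for $T^{\pm1}$,
\begin{equation}\label{tail}
\E\,\#\{\text{singular values of }T_\chi^{\pm1}\text{ above }x\}\le Cnx^{-c},
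\end{equation}
with constants independent of $i$.

Any ultraproduct of the $\sigma_{i,k}$ with $i\to\infty$ satisfies the assumptions of Section \ref{sec:transfer}. The limit of the harmonic projections is harmonic and has the full dimension $|\chi(\Sigma)|$, so it is $V=H_1(\Sigma;\cU)$. By \eqref{tail}, the transfer operators and their inverses are bounded in measure, and they represent $T^{\pm1}$. Lemma \ref{volume} and Fatou's lemma now give, for each $m$,
\begin{equation}\label{local}
\liminf_{i\to\infty}\frac1n\,\E\log\|{\textstyle\bigwedge^d}\Pi_m\|\ge m\,\frac{\vol(N)}{6\pi}-C .
\end{equation}
We need to exchange the limits in $i$ and $m$. For Lagrangians $p,q\subset V_\chi$, let $r_\eta(p,q)$ be the number of principal angles between them with sine less than $\eta$.

\begin{prop}\label{transverse}
For every $\epsilon>0$ there are $k$ and $\eta>0$ with the following property for all large $i$. If $p,q\subset V_\chi$ are random Lagrangians, and $(\chi,p,q)$ is independent of $z_1,\dots,z_k$, then $\E\,r_\eta(\Pi_kp,q)\le\epsilon n$.
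\end{prop}

\begin{proof}
Suppose this fails for some $\epsilon$. For each $k$, take a counterexample with $i\ge k$ and $\eta=\eta_k$ very small. For $1\le j\le k$ put $p_j=\Pi_jp$ and $q_j=\Pi_j\Pi_k^{-1}q$. By \eqref{tail}, if $\eta_k$ is small enough in terms of $k$, then $\E\,r_{1/k}(p_j,q_j)\ge\epsilon n/2$ for every $j$.

Pass to the ultraproduct of the $\sigma_{i,k}$. The sums $\bigoplus p_j$ and $\bigoplus q_j$ give isotropic subspaces $\mathbf p,\mathbf q\subset V$. They are $T$-invariant, because invariance fails at only one of the $k$ levels. Their intersection $K$ is nonzero and $T$-invariant.

Let $\cD$ be the ultraproduct of the algebras of operators that are block diagonal for the components of the preimage of $\Sigma$ in $N^{i,k}$. Let $\mathsf E$ be the conditional expectation onto $\cD$, which deletes the other blocks. Let $W_0\in\cD$ be the support of $\mathsf E(K)$. It contains $K$.

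\emph{Step 1: $W_0$ is isotropic.} Enlarge the probability spaces by an operator $w$ that multiplies the components by new independent random signs. Replacing $z_j$ by $e^{\sqrt{-1}\,tw}z_j$, for real $t$, preserves its law, rotates $p_j$, and fixes $q_j$. Applying this to each level separately, we see that
$$K_t=(e^{\sqrt{-1}\,tw}\mathbf p)\cap\mathbf q$$
has the same dimension as $K$. The operator $2-\mathbf p-\mathbf q$ has kernel $K$ and has norm $O(t)$ on $K_t$. Hence $\|K_t-K\|_2\to0$ as $t\to0$.

Isotropy of $\mathbf q$ gives $KJK_t=0$, and isotropy of $\mathbf p$ gives $KJe^{-\sqrt{-1}\,tw}K_t=0$. As $w^2=1$, it follows that $KJwK_t=0$ for small $t\ne0$, and so $KJwK=0$. Averaging over the signs,
$$0=\|KJwK\|_2^2=\tr\big(\mathsf E(K)J\,\mathsf E(K)J\big).$$
Therefore $W_0JW_0=0$.

\emph{Step 2: the invariant part of $W_0$ lies in $\cD$.} Put $W^\pm=\bigcap_{j\ge0}T^{\mp j}W_0$. Each is mapped into itself by $T^{\pm1}$, hence onto itself. So
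$$W^+=W^-=W:=\bigcap_{j\in\Z}T^jW_0\supset K.$$

Components of the surface are edges of the dual graph, directed by the flow. Say that a sequence of operators has \emph{bounded future range} if its $(e,e')$ block vanishes unless the midpoints of $e$ and $e'$ are joined by a path of bounded length that ends at its initial height and never goes below it. The bounded sequences of this kind generate a von Neumann algebra $\mathcal F^+\supset\cD$.

The transfer operator maps the edges entering a vertex to those leaving it. So do its truncations $T1_{|T|\le x}$. If $Z\in\mathcal F^+$ is a subspace, then $T^*(1-Z)T$ is therefore affiliated with $\mathcal F^+$, and its kernel $T^{-1}Z$ lies in $\mathcal F^+$. Thus $W^+\in\mathcal F^+$. In the same way, $W^-$ lies in the algebra $\mathcal F^-$ defined by paths that never go above their initial height.

In a tree, two distinct midpoints cannot be joined by paths of both kinds, since both would contain the geodesic between them. The girths tend to infinity, so $\tr(xy)=\tr(\mathsf E(x)\mathsf E(y))$ for $x\in\mathcal F^-$ and $y\in\mathcal F^+$. Hence
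$$\|W\|_2^2=\tr(W^-W^+)=\|\mathsf E(W)\|_2^2,$$
and $W\in\cD$.

So $W$ is nonzero, isotropic, $T$-invariant, and invariant under the periodic functions on sheets. This contradicts Proposition \ref{noisotropic}.
\end{proof}

Let $\Lambda(\chi)=\lim_k k^{-1}\E_z\log\|\bigwedge^d\Pi_k\|$ be the sum of the top $d$ Lyapunov exponents.

\begin{prop}\label{exponents}
We have $\liminf_{i}\,n_i^{-1}\E\,\Lambda(\chi)\ge\vol(N)/6\pi$.
\end{prop}

\begin{proof}
Let $\Pi$ preserve $h$. By the Cartan decomposition of $\mathrm U(d,d)$, its singular values are $s_1\ge\dots\ge s_d\ge1$ and their inverses. The latter are attained on a Lagrangian $q$.

Let $p'$ be a Lagrangian and $r=r_\eta(p',q)$. By the minimax principle, the $j$-th singular value of $\Pi|_{p'}$ is at least $\eta s_{j+r}$ for $j\le d-r$. It is always at least $1/s_{d+1-j}$. So the volume distortion satisfies
\begin{equation}\label{jac}
\log\Jac(\Pi|_{p'})\ge\log\|{\textstyle\bigwedge^d}\Pi\|-2\log\|{\textstyle\bigwedge^r}\Pi\|-d\log(1/\eta).
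\end{equation}

Fix $\epsilon$, take $k,\eta$ from Proposition \ref{transverse}, and let $m\ge1$. For each $\chi$, choose measurably a Lagrangian $p$ minimizing $\E_z\log\Jac(\Pi_{k+m}|_p)$. Successive blocks of $k+m$ factors are independent, so $(k+m)\Lambda(\chi)$ is at least this minimum.

Apply \eqref{jac} to $p'=\Pi_kp$ and to the product $\Pi$ of the last $m$ factors. Its Lagrangian $q$ does not depend on $z_1,\dots,z_k$, so $\E\,r\le\epsilon n$ for large $i$. By \eqref{tail} and the Cauchy--Schwarz inequality,
$$\E\log\|{\textstyle\bigwedge^r}\Pi\|\le m\,\E\log\|{\textstyle\bigwedge^r}T_\chi\|\le Cmn\sqrt\epsilon .$$
Also $\E\log\Jac(\Pi_k|_p)\ge-Ckn$. With \eqref{local} we obtain
$$(k+m)\liminf_i\frac{\E\,\Lambda(\chi)}{n}\ge m\,\frac{\vol(N)}{6\pi}-Cm\sqrt\epsilon-C\big(k+\log(1/\eta)\big).$$
Let $m\to\infty$, and then $\epsilon\to0$.
\end{proof}

We can now assemble the tower.

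\begin{proof}[Proof of Theorem \ref{main}]
Since $\alpha(\Gamma)=\Z$, the manifold $N$ is the mapping torus of a finite cover $(S_0,\phi_0)$ of $(S,\phi)$. Also $b_1(N)\ge2$, since $\beta\ne0$ vanishes on $\gamma$ and $\alpha$ does not.

Take $k$ prime to the divisibility of $\beta$ on $N^i$. Then $N^{i,k}$ is a connected regular cover of $N$. The character inducing $\sigma_{i,k}$ is Haar distributed on a subtorus $\T_{i,k}\subset\T(N^{i,k})$. This subtorus is invariant under the deck group and contains the pullback of $\T(N^i)$.

In \eqref{torsion}, the logarithm of the first factor has mean zero. The law of $\Pi_k$ is invariant under scalar phases, and its eigenvalue moduli are symmetric under inversion. So Jensen's formula gives
$$\int_{\T_{i,k}}\log|\Delta_{N^{i,k}}|=\E\log|\det(1-\Pi_k)|=\E\log\rho({\textstyle\bigwedge^d}\Pi_k),$$
where $\rho\ge1$ is the spectral radius.

For products of independent invertible matrices with a common compactly supported law, $k^{-1}\log\rho$ converges almost surely to the top Lyapunov exponent \cite{AS}. Apply this for each $\chi$, and then Fatou's lemma and Proposition \ref{exponents}. For any $\epsilon>0$, if $i$ is large and then $k$ is large, we get
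$$\frac1{kn_i}\int_{\T_{i,k}}\log|\Delta_{N^{i,k}}|>\frac{\vol(N)}{6\pi}-\epsilon .$$
Let $N'$ be the abelian cover of $N^{i,k}$ defined by $\T_{i,k}[q]$. It is regular over $N$. Given finitely many fibered classes $a$ of $N^i$, Lemma \ref{abelian} shows that for large $q$ all of them satisfy
\begin{equation}\label{good}
\frac{\log\Mah(\Delta^a_{N'})}{[N':N]}>\frac{\vol(N)}{6\pi}-\epsilon .
\end{equation}

Enumerate the pairs consisting of a regular finite cover of $N$ and an integral fibered class on it. Define $N_j$ to be such a cover $N'$, where $N^i$ covers $N_{j-1}$ and the first $j$ manifolds of the list, and \eqref{good} holds with $\epsilon=1/j$ for the first $j$ classes. This is a cofinal tower of regular covers of $N$.

Every fibered class of a finite cover of $M_\phi$ pulls back to a class $a$ in the list, on a manifold $\hat N$. The covers $N_j\to\hat N$, for large $j$, satisfy the hypothesis of Lemma \ref{jensen}. Its first assertion is (2). Its second assertion and Theorem \ref{L2} give (1) for small $s$, and so for all $s\le1/2$ after enlarging $C$.
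\end{proof}

\end{document}
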